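\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BBB}{{\mathcal B}}
\newcommand{\EEE}{{\mathcal E}}
\newcommand{\HHH}{{\mathcal H}}
\newcommand{\JJJ}{{\mathcal J}}
\newcommand{\KKK}{{\mathcal K}}
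\newcommand{\MMM}{{\mathcal M}}
\newcommand{\NNN}{{\mathcal N}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\RRR}{{\mathcal R}}
\newcommand{\TTT}{{\mathcal T}}
\newcommand{\UUU}{{\mathcal U}}
\newcommand{\XXX}{{\mathcal X}}
\newcommand{\YYY}{{\mathcal Y}}
\newcommand{\ZZZ}{{\mathcal Z}}
\newcommand{\ddb}{i\partial\bar\partial}

\title{Weighted projective bases of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given a Lagrangian fibration of a projective irreducible symplectic variety,
possibly singular, we show that its base is the quotient of a weighted
projective space by a finite group. An integrable system of K3-Fano flags shows
that the word ``weighted'' cannot be omitted.
\end{abstract}
\maketitle

\section*{Introduction}

Markushevich \cite{Ma} attached to a K3 surface $S$ a Lagrangian fibration,
formed by the intermediate Jacobians of the Fano 3-folds in which $S$ is
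anticanonical. Sacc\`a \cite{Sa} and Liu--Liu--Xu \cite{LLX} gave criteria for
compactifying integrable systems of this kind. The compactification of
\cite{LLX} is an irreducible symplectic variety, in general singular. This is a
projective symplectic variety $(X,\sigma)$ such that $\sigma$ generates the
algebra of reflexive forms on every finite cover of $X$ \'etale in codimension
one. For the system of cubic 5-folds through a cubic 4-fold, Liu--Liu--Xu found
the base $\PP(1^{15},2^6,3)$. They conjectured that the base $B$ of any
Lagrangian fibration of an irreducible symplectic variety of dimension $2n$ is
a quotient of $\PP^n$ (\cite{LLX}, Conjecture 1.4).

In this paper, we prove that
$$
B\simeq\PP(w_0,\ldots,w_n)/G,
$$
where $G=\pi_1(B_\reg)$ is finite and acts freely in codimension one (Theorem
\ref{main}). Nothing is assumed about the singularities of $X$, its second Betti
number or the fibers. If $X_\reg$ is simply connected, then $B$ is a weighted
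projective space, and so is the quotient of $\PP^n$ by a finite abelian group.
In general, $B$ is obtained from $\PP^n$ by two successive finite quotients. We
also show that one quotient is not always enough: the quartic 3-folds through a
K3 surface with an action of $PSL_2(\mathbb F_7)$ provide a counterexample with
$n=30$ (Theorem \ref{example}). Thus the conjecture is true if a quotient means
the image under a finite morphism, and false if it means the orbit space of a
single finite group.

Several cases were known. Hwang \cite{Hw} proved that $B\simeq\PP^n$ when $X$ and
$B$ are smooth; see \cite{Mat} for singular $X$ and smooth $B$, and \cite{BS},
\cite{LT} for other proofs. For smooth $X$, the hypothesis on $B$ was removed in
dimension 4 by Ou \cite{Ou} and Huybrechts--Xu \cite{HX}. After the work of
M\"uller--Xu \cite{MX} on isolated quotient singularities, it was removed in all
dimensions in \cite{OAI}; see also \cite{L1}, \cite{Ki}. These papers use the
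smoothness of $X$ to exclude the singular points of $B$. For singular $X$ such
points do occur, and the problem is to find the global shape of $B$. Liu
(\cite{L1}, Remark 3.6) observed that $B$ is a finite image of an abelian variety
when $b_2(X)\geq 5$. The only result we borrow from this recent work is a local
one, due to Xu \cite{Xu} and Liu \cite{L2}, which implies that $B$ is an orbifold.

Our proof starts from the special K\"ahler metric, as does that of Li--Tosatti
\cite{LT}. Its curvature controls the tangent bundle only along curves not
contained in the discriminant, whereas on an orbifold the rational curves of
least degree may all lie in a proper subvariety. We overcome this by proving that
the tangent bundle is nef. The tools are a plurisubharmonic function on the
twisted cotangent bundle, introduced for smooth metrics by Greb--Wong \cite{GW},
and a flip. We then follow the strategy of Mori \cite{Mo}, which Li--Zhou
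\cite{LZ} adapted to orbifolds with ample tangent bundle; compare \cite{HS} for
smooth metrics of positive curvature. As in Bakker--Schnell \cite{BS}, trivial
summands of the tangent bundle along curves are ruled out by Hodge theory. The
curves finally yield a vector field of negative weight on the affine cone over
$B$, an object familiar from \cite{Wa}, and its flow moves the vertex.

In Sect. \ref{LF}, we collect the known properties of the base. Sect. \ref{SK}
contains estimates for the special K\"ahler metric, from which we deduce the
nefness in Sect. \ref{TC}. In Sect. \ref{DT}, we study the orbifold rational
curves of least degree. The main theorem is proved in Sect. \ref{SB}, and the
counterexample is constructed in Sect. \ref{KF}.

\section{Lagrangian fibrations}\label{LF}

We work over $\CC$. A symplectic variety is a normal variety $X$ with a symplectic
form $\sigma$ on $X_\reg$ that extends holomorphically to a resolution. Let $X$
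be projective of dimension $2n$. A Lagrangian fibration is a surjective morphism
$\pi:X\to B$ onto a normal projective variety whose general fiber is a Lagrangian
abelian variety contained in $X_\reg$.

\begin{lemma}[Schwald, \cite{Sch}; see also \cite{LLX}, Sect. 2]\label{schwald}
Every irreducible component of every fiber of $\pi$ has dimension $n$ and meets
$X_\reg$. If $X$ is irreducible symplectic, then $B$ is a $\QQ$-factorial klt
Fano variety of Picard number $1$.
\end{lemma}

\begin{lemma}[Xu, \cite{Xu}, Theorem 1.2; Liu, \cite{L2}, Theorem 1.3]\label{xu}
A normal analytic germ which is the image of a smooth germ under a finite
surjective map is a quotient singularity.
\end{lemma}

For $b\in B$, choose $x\in X_\reg$ over $b$. A general smooth $n$-dimensional germ
through $x$ meets $\pi^{-1}(b)$ only at $x$, so it is finite and surjective over
$(B,b)$. Hence $B$ has quotient singularities. Let $\BBB$ be its canonical stack.
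This is a smooth Deligne--Mumford stack with coarse space $B$, whose stabilizers
are trivial exactly over $B_\reg$. A chart is an \'etale map from a complex
manifold to $\BBB$. We write $\TTT$ and $\Omega$ for the tangent and cotangent
bundles of $\BBB$.

In Sects. \ref{SK}--\ref{DT}, $X$ is any projective symplectic variety, $n\geq2$,
and we assume:
\begin{equation}\label{star}
\text{$B$ is Fano of Picard number 1, and $B_\reg$ is simply connected.}
\end{equation}
Then $\Pic\BBB=\Pic B_\reg$ is torsion free, hence generated by an ample line
bundle $H$. Since $H^q(B,\OOO_B)=0$ for $q>0$, we have $H^2(B,\RR)=\RR\,c_1(H)$,
and $\BBB$ has no nonzero holomorphic $q$-forms for $q>0$. We denote by
$\YYY\to\BBB$ the complement of the zero section in $H^{-1}$.

An open set is called big if its complement is analytic of codimension $\geq2$.
We abbreviate plurisubharmonic to psh. By the theorems of Grauert--Remmert, a psh
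function defined outside a nowhere dense analytic subset of a normal space
extends to a psh function if it is locally bounded above, and a psh function on a
big open set always extends.

\section{Special K\"ahler metric}\label{SK}

Let $B^0\subset B_\reg$ be a dense affine open set over which $\pi$ is smooth, and
$\Delta=B\setminus B^0$. Let $\eta$ be a Fubini--Study form on $X$. Integrating
$\sigma$ along a locally constant class $\gamma\in H_1(X_b,\CC)$, we get a closed
holomorphic 1-form $\theta(\gamma)$, defined locally on $B^0$ (see \cite{DM}). If
$A_i,A_i'$ is a basis of $H_1(X_b,\RR)$, symplectic for $\eta$, then
$$
\theta(A_i)=da_i,\qquad \theta(A'_i)=da'_i,\qquad da'=\tau\,da,
$$
where the $a_i$ are local coordinates and $\tau$ is the period matrix. The special
K\"ahler metric (see \cite{Fr}) is
$$
\omega=i\sum\Im\tau_{jk}\,da_j\wedge d\bar a_k=\ddb K,\qquad K=\Im(\bar a\cdot a').
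$$
It does not depend on the basis. Indeed, up to a constant factor it is the fiber
integral of $\sigma\wedge\bar\sigma\wedge\eta^{n-1}$, that is,
\begin{equation}\label{hodge}
\|v\|^2=\mathrm{const}\cdot\int_{X_b}i\,(v\lrcorner\,\sigma)\wedge
\overline{(v\lrcorner\,\sigma)}\wedge\eta^{n-1},\qquad v\in T_bB.
\end{equation}
As $\Im\tau$ is pluriharmonic, the bisectional curvature at $v,v'$ is
$\frac14\|Q(v,v',\cdot)\|^2\geq0$, where $Q=(\partial\tau_{jk}/\partial a_l)$ is
the Donagi--Markman cubic.

\begin{lemma}\label{local}
Let $b_0\in\Delta\cap B_\reg$.

(i) Any $1$-form holomorphic at $b_0$ has bounded $\omega$-norm near $b_0$.

(ii) Assume that $\Delta$ is smooth at $b_0$, and let $U$ be a small polydisc
around $b_0$. Then $\omega$ has a potential $K$ on $U\setminus\Delta$ with $K$ and
$\|\partial K\|$ bounded. If $\gamma$ is invariant under the monodromy of
$U\setminus\Delta$, then $\theta(\gamma)$ is holomorphic on $U$.
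\end{lemma}

\begin{proof}
(i) Take a small ball $O\subset X_\reg$ centered at a point over $b_0$. If $u$ is
holomorphic at $b_0$, the Hamiltonian field $v_u$ of $u\circ\pi$ is bounded on $O$
and tangent to the fibers, and $du(v)=\pm(v\lrcorner\,\sigma)(v_u)$. So
\eqref{hodge} gives $|du(v)|^2\operatorname{vol}(X_b\cap O)\leq C\|v\|^2$. The
equidimensional map $\pi$ is open, so $X_b$ meets the ball of half the radius for
$b$ near $b_0$. By Lelong's inequality, the volume is bounded below.

(ii) Let $(u,x)$ be coordinates with $\Delta=\{u=0\}$, and make a base change
$u=w^m$ so that the monodromy becomes unipotent. We can choose the basis with all
the $A_i$ invariant. Then
$$
\tau=\frac{\log w}{2\pi i}N+\tau_0(w,x),
$$
with $N$ real symmetric and $\tau_0$ holomorphic, and $\Im\tau$ is bounded below
by a positive definite matrix. The coefficients of $\omega$ in the coordinates
$(w,x)$ are locally integrable, because $\omega$ is the fiber integral of a smooth
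form on a resolution of the pulled back family. Hence the forms $\theta(A_i)$ are
$L^2$, and so holomorphic. We normalize the $a_i$ to vanish at the origin.

The equation $d\tau\wedge da=0$ shows that $Na$ is constant on $\{w=0\}$, hence
divisible by $w$. It follows that $a'=\frac{\log w}{2\pi i}Na+a''$ with $a''$
holomorphic. So $K$ is single valued and bounded. Further,
$2i\,\partial K=(\tau\bar a-\bar a')\cdot da$, and the vector
$$
\tau\bar a-\bar a'=\frac{\log|w|^2}{2\pi i}N\bar a+\tau_0\bar a-\bar a''
$$
is bounded. Since $(\Im\tau)^{-1}$ is bounded, so is $\|\partial K\|$. Averaging
$K$ over $\mu_m$, we get the required potential. Finally, an invariant class is
$\gamma=p\cdot A+p'\cdot A'$ with $Np'=0$. Then $\theta(\gamma)$ is the
differential of the holomorphic function $p\cdot a+p'\cdot a''$, which can also be
averaged over $\mu_m$.
\end{proof}

The bounded potentials of (ii) extend to psh functions on $U$, and their
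differences extend to pluriharmonic functions. Thus $\omega$ extends to a closed
positive $(1,1)$-current on a big open set, and hence on $\BBB$. Its class is a
positive multiple of $c_1(H)$. After multiplying $\omega$ by a constant, we can
write $\omega=\ddb\varphi$, where $\varphi=-\log|e|^2$ is the psh weight of a
singular metric on $H$ in a local frame $e$. On the cotangent bundle of a chart
with such a frame, we set, over $B^0$,
$$
\psi(\xi)=\|\xi+\partial\varphi\|^2 .
$$

\begin{proposition}\label{psh}
The weights $\varphi$ are locally bounded. For any $c>0$, the functions
$$
\log\|\xi\|^2,\qquad\psi-\varphi,\qquad\log(\psi+c)+\varphi/c
$$
extend to psh functions on the whole cotangent bundle of the chart.
\end{proposition}

\begin{proof}
We first work over $B^0$. The first function is psh because $\Omega$ has
seminegative curvature. For the others, it suffices to compute along holomorphic
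sections $\xi$, whose tangent vectors are dense among all tangent vectors. Put
$\beta=\xi+\partial\varphi$. The $(0,1)$-derivative of $\beta$ is the metric
tensor, which is parallel. For a tangent vector $v$, let $x=\|\nabla_v\beta\|$ and
$y=\|\nabla_{\bar v}\beta\|=\|v\|$. The curvature term being nonnegative, we get
$$
\psi_{v\bar v}\geq x^2+y^2,\qquad|\psi_v|^2\leq\psi\,(x+y)^2 .
$$
Hence $\ddb\psi\geq\omega$, and
$$
(\psi+c)\psi_{v\bar v}-|\psi_v|^2\geq cx^2-2\psi xy\geq-\psi^2y^2/c,
$$
which gives $\ddb\log(\psi+c)\geq-\omega/c$.

By Lemma \ref{local}, the three functions are locally bounded above on a big open
set, so they extend. In particular, $\psi-\varphi$ is locally bounded above
everywhere. As $\psi\geq0$, the psh function $\varphi$ is locally bounded below.
\end{proof}

\section{Twisted cotangent bundle}\label{TC}

The quotient $\EEE=T^*\YYY/\CC^*$ is a vector bundle on $\BBB$ which fits into an
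exact sequence
$$
0\longrightarrow\Omega\longrightarrow\EEE\xrightarrow{\ t\ }\OOO\longrightarrow0 .
$$
A frame $e$ of $H$ is a fiber coordinate on $\YYY$, and we write covectors as
$\xi-t\,d\log e$. The form $\xi+t\,\partial\varphi$ does not depend on $e$. In
particular, $\psi$ is a global function on the twisted cotangent bundle $\{t=1\}$.

Let $P$ be the coarse space of the bundle of lines in $\EEE$, and $D\subset P$ the
divisor $\{t=0\}$. Then $P$ is projective with quotient singularities,
$K_P\sim-(n+1)D$, and $P\setminus D$ is the coarse space of $\{t=1\}$. The pullback
of $H$ to $P$ is denoted by the same letter.

\begin{lemma}\label{klt}
There is a rational $\epsilon>0$ such that, for every ample $\QQ$-divisor $A$ on
$P$, there exists a klt pair $(P,\Gamma)$ with $K_P+\Gamma\sim_\QQ\epsilon D+A$.
\end{lemma}

\begin{proof}
Put $\Psi_c=\|\xi+t\,\partial\varphi\|^2+c|t|^2=|t|^2(\psi(\xi/t)+c)$. By Proposition
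\ref{psh}, $\log\Psi_c+\varphi/c$ is psh for $t\neq0$ and locally bounded above. So it
is a psh weight $\chi_c$ on $D+H/c$. Integration along the fibers gives
$$
\int_{\{t=1\}}\Psi_c^{-n-1}\,|d\xi\wedge dz|^2=\frac{\mathrm{const}}{c}\int_{B^0}\omega^n,
$$
where $z$ are coordinates on the base. The last integral is finite, since
$\varphi$ is locally bounded. As $-K_P\sim(n+1)D$, this means that
$\exp(-(n+1)\chi_c)$ is locally integrable in the orbifold charts of $P$. By the
openness theorem \cite{Be}, so is $\exp(-(n+1+2\epsilon)\chi_c)$ for some rational
$\epsilon>0$. The weights $\chi_c$ differ by locally bounded functions, so
$\epsilon$ is independent of $c$.

Let $M=(n+1+\epsilon)(D+H/c)$, with $c$ an integer so large that
$A'=A-(n+1+\epsilon)H/c$ is ample. We need a klt boundary $\Gamma\sim_\QQ M+A'$, and
this is supplied by Demailly's approximation \cite{Dem}. On a resolution
$\mu:\tilde P\to P$, there is a fixed ample divisor $L$ such that, for divisible $m$,
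some sections $s_j$ of $m\mu^*M+L$ satisfy
$\frac1m\log\sum|s_j|^2\geq(n+1+\epsilon)\chi_c-O(1)$. Let $\Gamma_m$ be the divisor
of their general linear combination. The exceptional divisor
$\mu^*\mu_*\Gamma_m-\Gamma_m=\mu^*\mu_*L-L$ does not depend on $m$. So, by H\"older's
inequality and Bertini's theorem, $(P,\frac1m\mu_*\Gamma_m)$ is klt for large $m$. It
remains to add a general effective representative of the ample class
$A'-\frac1m\mu_*L$.
\end{proof}

\begin{proposition}\label{nef}
The divisor $D$ is nef. Hence the tangent bundle of $\BBB$ is nef.
\end{proposition}

\begin{proof}
The second assertion follows from the first, because $D|_D$ is the tautological
class of $\TTT$. Suppose that $D$ is not nef. By Lemma \ref{klt} and the cone
theorem, there is a contraction $g:P\to P'$ of an extremal ray on which both
$K_P+\Gamma$ and $D$ are negative. The contracted curves lie in $D$. They do not
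cover $D$, since $D|_D$ has the psh weight $\log\|\xi\|^2$ and so is
pseudoeffective. Thus $g$ is small, and its flip $g^+:P^+\to P'$ exists by
\cite{BCHM}.

The divisor $D$ is positive on the fibers of $P\to B$, so $H$ is positive on the
ray. Hence, for some positive integers $k,k'$, the divisor $kH+k'D$ is the pullback
of a line bundle on $P'$. It follows that the transforms $D^+$ and $-H^+$ are
$g^+$-ample. We may assume that $kH$ is very ample on $B$ and $kH^+$ is Cartier.

We claim that $\Exc(g^+)\subset D^+$. Let $p\in\Exc(g^+)\setminus D^+$, and let $e$
be a frame of $kH^+$ near $p$. A basis $s_j$ of $H^0(B,kH)$ gives sections of $kH^+$.
They vanish on all the curves contracted by $g^+$, and so at $p$. Our metric on $H$
has locally bounded weights. Therefore, outside $\Exc(g^+)$,
$$
\varphi_e:=-\tfrac1k\log|e|^2=\tfrac1k\log\sum|s_j/e|^2+O(1),
$$
and this tends to $-\infty$ at $p$. On the other hand, $\psi-\varphi_e$ is psh on a
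big open subset of a neighborhood of $p$, hence bounded above near $p$. This is
impossible, for $\psi\geq0$. The claim follows.

Choose an affine open $W'\subset P'$ meeting $g(\Exc(g))$, such that $kH+k'D$ is
trivial on $W=g^{-1}(W')$. By the claim, $W\setminus D$ is isomorphic to the
complement of the relatively ample divisor $D^+$ in $(g^+)^{-1}(W')$. So
$W\setminus D$ is affine.

Consider the bigraded ring
$$
\RRR=\bigoplus_{a,b\in\ZZ}\RRR_{a,b},\qquad\RRR_{a,b}=H^0(W,aH+bD).
$$
Its elements are determined over $B_\reg$, so $\RRR$ is the ring of regular functions
on an open subset of the cotangent bundle of the smooth variety $\YYY|_{B_\reg}$. Thus
it has a Poisson bracket of bidegree $(0,-1)$. The element $t\in\RRR_{0,1}$ is the
Hamiltonian of the $\CC^*$-action on $\YYY$, so, with a suitable sign convention,
$\{t,F\}=aF$ for $F\in\RRR_{a,b}$. By the choice of $W$, there is a unit
$\vartheta\in\RRR_{k,k'}$. The derivation $\delta=\{\cdot,\vartheta\}/(k\vartheta)$
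has bidegree $(0,-1)$, and $\delta(t)=1$.

As $-D$ is $g$-ample, some line bundle $-mD$ with $m>0$ is generated on $W$ by
sections $F_i\in\RRR_{0,-m}$. The functions $t^mF_i$ have no common zero on the affine
variety $W\setminus D$. By the Nullstellensatz, $t^l=\sum F_iG_i$ for some $l>0$ and
$G_i\in\RRR_{0,l+m}$. Applying $\delta^l$, we obtain
$$
l!=\sum_{i}\sum_{j=0}^l\binom lj\,\delta^j(F_i)\,\delta^{l-j}(G_i).
$$
Here $\delta^{l-j}(G_i)$ is a section of $(m+j)D$, which is negative on the curves
contracted by $g$. So every summand vanishes on these curves, a contradiction.
\end{proof}

\section{Deformations of teardrops}\label{DT}

Let $C_\ell=[(\CC^2\setminus0)/\CC^*]$, where the coordinates $(u,s)$ have weights
$(1,\ell)$, $\ell\geq1$. We mark the ordinary point $0=\{s=0\}$ and the point
$\infty=\{u=0\}$ with stabilizer $\mu_\ell$. The canonical bundle is
$\OOO(-0-\infty)=\OOO(-\ell-1)$. A teardrop is a nonconstant representable morphism
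$f:C_\ell\to\BBB$, and its degree is $\deg f^*H$. The degrees are positive rational
numbers with bounded denominators.

We use the twisted stable maps of Abramovich--Vistoli \cite{AV}. For given genus,
degree and number of markings, they form a proper stack, quasi-finite over the stack
of stable maps to $B$. This also holds for tame stacks over a Noetherian base. Let
$r$ be the least degree of a teardrop; the existence of teardrops is recalled after
the next lemma. Let $\KKK$ be the stack of twisted stable maps of genus 0 and degree
$r$ with two markings $0,\infty$, the first of which is an ordinary point.

\begin{lemma}\label{proper}
A map in $\KKK$ is either a teardrop, or a teardrop attached to one contracted
component which carries both markings. Over the complement of the diagonal,
$(\ev_0,\ev_\infty):\KKK\to B\times B$ is proper and quasi-finite, and its fibers
consist of teardrops.
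\end{lemma}

\begin{proof}
Suppose that the source is reducible, and root its dual tree at the component
containing $\infty$. A leaf has at most two special points, and only its node can be
stacky. So it is not contracted and is a teardrop, of degree $\geq r$. Hence there is
only one leaf, and the other components form a contracted chain. By stability each of
them contains the marking $0$, so there is just one.

The maps $\PP^1\to B$ of fixed degree which send $0,\infty$ to two given distinct
points form, modulo $\CC^*$, a quasi-affine variety. To see this, write them by
polynomials and normalize the first and the last coefficients. A proper family of
such maps is therefore finite.
\end{proof}

Teardrops exist by Mori's method (see \cite{CT}, \cite{LZ}). We recall the argument.
Reduce modulo a large prime, and take a complete curve of positive genus in $B_\reg$.
After composition with a power of Frobenius, it deforms with a point fixed. By the
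rigidity lemma, some twisted stable limit of the graphs has a rational tail, and a
leaf of this tail is a teardrop. For a teardrop $f$ of least degree, Lemma
\ref{proper} gives $\deg f^*\TTT<\chi(f^*\TTT)\leq2n+1$. This bound does not depend
on the prime, so teardrops exist in characteristic 0.

Vector bundles on $C_\ell$ split \cite{MT}. By Proposition \ref{nef}, for any teardrop,
\begin{equation}\label{split}
f^*\TTT\simeq\bigoplus_{i=1}^n\OOO(m_i),\qquad m_i\geq0 .
\end{equation}
Thus $H^1(f^*\TTT(-0))=0$, and the nonzero sections of $f^*\Omega$ vanish nowhere. We
put $q(f)=h^0(f^*\Omega)$.

The open substack of teardrops in $\KKK$ is smooth, and $\ev_0$ is smooth on it. Fix a
connected component $\UUU$ of this substack. The parametrized maps $C_\ell\to\BBB$ in
$\UUU$ form a $\CC^*$-torsor $\HHH\to\UUU$. It is a connected component of the stack
of all representable maps, so it is preserved by the substitutions
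$(u,s)\mapsto(\lambda u,s+au^\ell)$.

\begin{lemma}\label{conn}
The fibers of $\ev_0:\HHH\to\BBB$ over $B_\reg$ are connected.
\end{lemma}

\begin{proof}
A reducible map in $\KKK$ with $\ev_0\in B_\reg$ has no stacky points, by Lemma
\ref{proper}. It satisfies $H^1(f^*\TTT(-0))=0$ as well. So $\ev_0:\KKK\to\BBB$ is
smooth and proper over $B_\reg$, and its Stein factorization is \'etale there. Since
$B_\reg$ is simply connected, each connected component of $\KKK|_{B_\reg}$ has
irreducible fibers. The irreducible stack $\UUU|_{B_\reg}$ is open in one of them.
\end{proof}

The next lemma uses the abelian fibers once more. It says that a 1-form given along a
complete curve extends to a neighborhood of the curve. We write $h^{-1}$ for the
inverse image of sheaves of groups in the analytic topology.

\begin{lemma}\label{extend}
Let $h:C\to\BBB$ be a morphism from a smooth connected projective curve whose image
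meets $B^0$. Then $H^0(C,h^{-1}\Omega)\to H^0(C,h^*\Omega)$ is surjective.
\end{lemma}

\begin{proof}
Let $\rho:\XXX\to\BBB$ be the normalization of $X\times_B\BBB$. Since $\pi$ is
equidimensional, $\XXX\to X$ is \'etale in codimension one. So a 1-form $\xi$ on a
chart defines, by means of $\sigma$, a vector field $v_\xi$ on a big open subset of the
preimage of the chart. By normality, $v_\xi$ extends to a derivation of the structure
sheaf. Evaluating on $v_\xi$ the logarithmic differentials of the transition functions
of the polarization, we get a morphism of coherent sheaves
$$
\kappa:\Omega\longrightarrow R^1\rho_*\OOO_\XXX ,
$$
which is an isomorphism over $B^0$. Over $B^0$, compose the natural map
$R^1\rho_*\CC\to R^1\rho_*\OOO_\XXX$ with $\kappa^{-1}$. Up to a constant factor, the
result is the map $\theta$, once $H^1$ and $H_1$ of the fibers are identified by the
polarization. By Lemma \ref{local}(ii) and Hartogs' theorem, it extends to a morphism
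$\theta':R^1\rho_*\CC\to\Omega$ on $\BBB$.

Let $\alpha\in H^0(C,h^*\Omega)$. Consider the projective scheme $Z=\XXX\times_\BBB C$
and its projection $\rho_C:Z\to C$. By base change, $\kappa(\alpha)$ gives a section of
$R^1\rho_{C*}\OOO_Z$. As $C$ is a curve, it lifts to $\alpha_Z\in H^1(Z,\OOO_Z)$. By
Du Bois \cite{DB}, the composition
$$
H^1(Z,\CC)\longrightarrow H^1(Z,\OOO_Z)\longrightarrow\operatorname{gr}^0_FH^1(Z,\CC)
$$
is surjective, and the second map is functorial and is an isomorphism for smooth
varieties. So some $\gamma\in H^1(Z,\CC)$ has the same image as $\alpha_Z$ in
$H^1(X_b,\OOO)$ for all the fibers over $B^0$. By proper base change, $\gamma$ defines a
section of $h^{-1}R^1\rho_*\CC$. Then $\theta'(\gamma)$ is a section of $h^{-1}\Omega$
whose image in $h^*\Omega$ equals $\alpha$ over $B^0$, hence everywhere.
\end{proof}

\begin{proposition}\label{ample}
For every $f\in\HHH$, we have $H^1(f^*\TTT(-0-\infty))=0$, and
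$H^0(f^*\TTT(-0-\infty))$ is spanned by the image of the vector field $u\partial_u$.
\end{proposition}

\begin{proof}
We first show that $q(f)=0$ if $f(0)\in B^0$. Let $h$ be the composition of $f$ with
the covering $\PP^1\to C_\ell$, $(u,v)\mapsto(u,v^\ell)$. By \eqref{split},
$H^0(h^*\Omega)=H^0(f^*\Omega)$. Lift a basis of this space to sections
$\alpha_1,\ldots,\alpha_q$ of $h^{-1}\Omega$. Since $\PP^1$ is compact, the same germs of
1-forms define linearly independent sections along all the maps $f'$ close to $f$. By
semicontinuity, they form a basis of $H^0(f'^*\Omega)$.

Let $N_f\subset T^*_{f(0)}B$ be the space of values at $0$ of the sections of
$f^*\Omega$. We have just seen that its dimension $q$ is locally constant, and that
locally on $\HHH$ it depends only on $f(0)$. By Lemma \ref{conn}, the spaces $N_f$
define an algebraic subbundle of $\Omega$ over a dense open set. Extend it to a
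saturated subsheaf $\NNN\subset\Omega$.

The $\alpha_i$ are sections of $h^{-1}\NNN$ near $0\in\PP^1$, hence on the whole of
$\PP^1$, because $\Omega/\NNN$ is torsion free. They are pointwise independent, so they
form a frame of $\NNN$ along $h$. Therefore $\det\NNN\in\ZZ H$ has degree zero on $f$
and is trivial. This gives a nonzero holomorphic $q$-form on $\BBB$, and so $q=0$.

Now let $\ZZZ$ be the component of the rigidified cyclotomic inertia stack of $\BBB$
which receives $\ev_\infty$. It is smooth, and its tangent space at $\ev_\infty(f)$ is
the space of $\mu_\ell$-invariants in the fiber of $f^*\TTT$ at $\infty$. The
differential of
$$
\Phi=(\ev_0,\ev_\infty):\UUU\longrightarrow\BBB\times\ZZZ
$$
has kernel $H^0(f^*\TTT(-0-\infty))/\CC\,u\partial_u$ and cokernel
$H^1(f^*\TTT(-0-\infty))\simeq H^0(f^*\Omega)^*$. So we have to prove that $\Phi$ is
\'etale. It is smooth over $B^0\times\ZZZ$, and quasi-finite off the diagonal by Lemma
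\ref{proper}. Hence the source and the target have the same dimension, and the locus
$\{q>0\}$ is the ramification divisor of $\Phi$.

Suppose that this divisor has a component. It is preserved by moving the marking $0$,
so $\Phi$ is quasi-finite at its general point $f$. Its image is then a divisor
contained in $\Delta\times\ZZZ$, and so is dense in $\Delta_1\times\ZZZ$ for a component
$\Delta_1$ of $\Delta$. By generic smoothness, every invariant vector at $\infty$ is the
value of some $v\in H^0(f^*\TTT)$ with $v(0)=0$. For $\alpha\in H^0(f^*\Omega)$, the
function $\alpha(v)$ is constant, hence zero. As $\alpha(\infty)$ is invariant, it follows
that $\alpha(\infty)=0$. Then $\alpha=0$, which contradicts $q(f)>0$.
\end{proof}

\section{Structure of the base}\label{SB}

\begin{theorem}\label{wps}
Let $\pi:X\to B$ be a Lagrangian fibration of a projective symplectic variety. If $B$
satisfies \eqref{star}, then $B$ is a weighted projective space.
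\end{theorem}

\begin{proof}
We may assume that $n\geq2$. Let $R=\bigoplus_{k\geq0}H^0(\BBB,kH)$ and $Y=\Spec R$.
Then $Y$ is a normal cone with vertex $o$, and $Y\setminus\{o\}$ is the coarse space of
$\YYY$. We will construct an automorphism of $Y$ which moves $o$.

Fix $f_0\in\HHH$ and an isomorphism $f_0^*H\simeq\OOO(d)$, where $d=r\ell>0$. Let $\MMM$
be the connected component through $f_0$ of the stack of maps $f\in\HHH$ endowed with
an isomorphism $f|_\infty\simeq f_0|_\infty$. For $f\in\MMM$, there is a unique
isomorphism $f^*H\simeq\OOO(d)$ which agrees with the fixed one at $\infty$. It defines
a lifting
$$
\hat f:\CC^2\setminus0\longrightarrow\YYY,\qquad
\hat f(\lambda u,\lambda^\ell s)=\lambda^d\hat f(u,s),
$$
and the point $z=\hat f(0,1)$ does not depend on $f$. Let $\bar z$ be its image in $B$.
The substitutions $u\mapsto\lambda u$ and $s\mapsto s+au^\ell$ fix the line $\{u=0\}$
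pointwise, so they define actions of $\CC^*$ and $\CC$ on $\MMM$. The map
$$
\ev:\MMM\longrightarrow\YYY,\qquad f\longmapsto\hat f(1,0)
$$
is $\CC^*$-equivariant of weight $d$.

The stack $\MMM$ is smooth, with tangent space $H^0(f^*\TTT(-\infty))$. By Proposition
\ref{ample}, $[\MMM/\CC^*]\to\BBB$ is \'etale. Since $\MMM\to\HHH$ is finite,
$[\MMM/\CC^*]$ is proper over $\UUU$, and by Lemma \ref{proper} it is proper over
$\BBB\setminus\{\bar z\}$. So $\ev$ is \'etale and proper over the big open subset
$Y^\circ=\YYY|_{B_\reg\setminus\{\bar z\}}$ of $Y$. The maps which meet $B_\reg$ have no
automorphisms. Thus $\ev^{-1}(Y^\circ)\to Y^\circ$ is a connected finite \'etale
covering.

The variety $Y^\circ$ is a $\CC^*$-bundle over a simply connected manifold, so its
fundamental group is cyclic. Its units are constant, and
$\Pic Y^\circ=\Pic\BBB/\ZZ H=0$. By Kummer theory it has no cyclic coverings. Hence
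$Y^\circ$ is simply connected, and $\ev$ is an isomorphism over $Y^\circ$.

The generator of the $\CC$-action now gives a vector field on $Y^\circ$, that is, a
derivation $\delta$ of $R$. For $F\in R_k$ and $f\in\MMM$,
$$
(\delta^jF)(\hat f(1,0))=\partial_s^j(F\circ\hat f)(1,0).
$$
Here $F\circ\hat f$ is a polynomial of weighted degree $kd$. So $\delta$ is locally
nilpotent, and the automorphism $\exp\delta$ of $Y$ sends $\hat f(1,0)$ to
$\hat f(1,1)$. Applying this to the map $\hat f(\lambda u,s)$, we see that it sends
$\hat f(\lambda,0)=\lambda^d\hat f(1,0)$ to $\hat f(\lambda,1)$. In the limit
$\lambda\to0$, it sends $o$ to $z$.

Therefore $(Y,o)\simeq(Y,z)$ is a quotient singularity. By the $\CC^*$-action, the smooth
part of a small neighborhood of $o$ has the same fundamental group as $Y_\reg$, and this
group is trivial because $Y^\circ\subset Y_\reg$. Hence $Y$ is smooth at $o$. Then $R$ is
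a polynomial ring, and $B=\Proj R$ is a weighted projective space.
\end{proof}

\begin{theorem}\label{main}
Let $\pi:X\to B$ be a Lagrangian fibration of a projective irreducible symplectic variety
of dimension $2n$. Then $G=\pi_1(B_\reg)$ is finite, and
$B\simeq\PP(w_0,\ldots,w_n)/G$ for some weights $w_i$ and an action of $G$ which is free
in codimension one. In particular, there is a finite surjective morphism $\PP^n\to B$.
If $X_\reg$ is simply connected, then $B$ is a weighted projective space.
\end{theorem}

\begin{proof}
The smooth locus of a klt Fano variety has finite fundamental group \cite{Br}. Let
$\tilde B\to B$ be the normal covering which extends the universal covering of $B_\reg$,
and $\tilde X$ the normalization of $X\times_B\tilde B$. As $\pi$ is equidimensional with
connected fibers, $\tilde X\to X$ is a connected covering with group $G$, \'etale in
codimension one. So $G$ is trivial if $X_\reg$ is simply connected. In any case,
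$\tilde X$ is irreducible symplectic, and $\tilde X\to\tilde B$ is a Lagrangian
fibration. By Lemma \ref{schwald}, $\tilde B$ satisfies \eqref{star}, and Theorem
\ref{wps} applies.
\end{proof}

\begin{remark}
For smooth $X$, we recover the theorem of \cite{Hw}, \cite{OAI}. Indeed, $X$ is simply
connected, $\pi$ lifts to $\rho:X\to\BBB$, and $R^i\rho_*\OOO_X\simeq\Omega^i_\BBB$
(\cite{L1}, Lemma 4.1). For $k>0$, this gives
$$
\chi(X,k\rho^*H)=\sum(-1)^i\chi(\BBB,\Omega^i_\BBB(k))=\#\{j:\ w_j\text{ divides }k\}.
$$
The left hand side is a polynomial in $k$, so all the $w_j$ are equal to 1.
\end{remark}

\begin{remark}
Theorem \ref{wps} also contains the conjecture of Bernstein--Schwarzman, proved case by
case by Rains \cite{Ra}: the quotient $B$ of $\CC^n$ by an irreducible crystallographic
group generated by complex reflections is a weighted projective space. Write $B=A/G$,
where $A$ is the quotient by the translations. The space $H^2(A,\QQ)^G$ has rank one and
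type $(1,1)$, so $B$ is projective of Picard number 1. It is Fano because $A\to B$ is
ramified in codimension one, and $B_\reg$ is simply connected because the reflections
generate the group. If $\bar A$ is the conjugate torus, an invariant Hermitian form makes
$(A\times\bar A)/G\to B$ a Lagrangian fibration.
\end{remark}

\section{K3-Fano flags with symmetry}\label{KF}

Let $S\subset\PP^3$ be the smooth quartic defined by
$F_0=x_1^3x_2+x_2^3x_3+x_3^3x_1+x_4^4$. This form is invariant under Klein's group
$G=PSL_2(\mathbb F_7)\subset SL_3\subset SL_4$. Let $L_k$ be the space of forms of degree
$k$ in $x_1,\ldots,x_4$, and $L_3'\subset L_3$ a $G$-invariant complement to the span of
the partial derivatives of $F_0$. To $p\in L=L_3'\oplus L_2\oplus L_1\oplus L_0$ we
associate the closure $V_p\subset\PP^4$ of $\{F_0+p=0\}\subset\CC^4$. This quartic 3-fold
meets the hyperplane at infinity along $S$. The space $L$ is a slice for the translations
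of $\CC^4$, and the homotheties act on its summands with weights $1,2,3,4$. So the flags
$(S,V_p)$ are parametrized by
$$
\tilde B=(L\setminus0)/\CC^*=\PP(1^{16},2^{10},3^4,4).
$$
A nontrivial element of $G$ is a scalar neither on $L_1$ nor on $L_2$. Hence $G$ acts on
$\tilde B$ freely in codimension one.

\begin{lemma}[Liu--Liu--Xu, \cite{LLX}, Theorem 1.1]\label{llx}
Let $\pi_0:X_0\to B$ be a morphism from a smooth quasi-projective symplectic variety onto
a big open subset of a normal projective variety. Assume that the symplectic form extends
holomorphically to a smooth compactification, that the very general fibers are simple
Lagrangian abelian varieties, and that $\pi_0$ is not isotrivial. Then $\pi_0$ extends to
a Lagrangian fibration $X\to B$ of a $\QQ$-factorial terminal irreducible symplectic
variety.
\end{lemma}

The possibility of applying this lemma to K3-Fano flags was suggested in \cite{LLX}.

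\begin{theorem}\label{example}
The variety $B=\PP(1^{16},2^{10},3^4,4)/PSL_2(\mathbb F_7)$ is the base of a Lagrangian
fibration of a $\QQ$-factorial terminal irreducible symplectic variety of dimension $60$.
It is not isomorphic to the quotient of $\PP^{30}$ by a finite group.
\end{theorem}

\begin{proof}
Polynomials of degree $\leq3$ have arbitrary 2-jets at one point and arbitrary 1-jets at
two points. Hence the singular $V_p$ form an irreducible divisor $\Delta$, and over a big
open set $U\subset\tilde B$ each of them has a single node and the total space is smooth.
We may assume that $U$ is $G$-invariant, that $\CC^*$ and $G$ act freely over it, and that
the relative intermediate Jacobian over $U^0=U\setminus\Delta$ extends to a
quasi-projective semiabelian scheme $\JJJ\to U$.

The vanishing cycles generate $H_3$ of $V_p\setminus S$, which is the Milnor fiber of
$F_0$. So they generate $H_3(V_p,\QQ)$, and they are conjugate up to sign. By
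\cite{De}, 4.4, the monodromy is Zariski dense in $Sp_{60}$. Thus $\JJJ$ is not isotrivial
and its very general fiber is simple.

The 3-form $\alpha=\Res\,dx_1\cdots dx_4/(F_0+p)$ is invariant under $\CC^*\times G$. It
has a logarithmic pole along $S$, with residue independent of $p$. By Griffiths'
description of $H^{2,1}(V_p)$ as the cubic part of the Jacobian ring, $\nabla\alpha$
identifies the tangent space of $U^0$ with $H^{2,1}(V_p)$. So the theorem of \cite{Ma}
provides a $G$-invariant symplectic form on $\JJJ|_{U^0}$. By its proof, this form is
$$
\sigma=\sum dz_i\wedge da_i,\qquad a_i=\int_{A_i}\alpha .
$$
Here the $A_i$ are one half of a symplectic basis of $H_3(V_p,\RR)$, lifted to
$V_p\setminus S$, and the $z_i$ are the coordinates on the Lie algebra of the fiber in the
basis $A_i$. To apply Lemma \ref{llx} to $\JJJ/G$, we have to check that $\sigma$ extends
to a compactification and is nondegenerate over $\Delta$.

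Consider a general point of a divisor at infinity in a smooth compactification of
$\JJJ|_{U^0}$. A ramified covering of its neighborhood is a polydisc $T$, with a smooth
divisor whose complement maps to $U^0$, and we may assume that the monodromy is unipotent,
with logarithm $N$. The variation of mixed Hodge structures $H^3(V_p\setminus S)$ is
admissible \cite{SZ}, \cite{Ka}, and its quotient of weight 4 is constant. The line $F^3$
maps isomorphically onto $F^3$ of this quotient, so $\alpha$ is a section of the canonical
extension. Hence $\nabla\alpha$ has a logarithmic pole, with residue $N\alpha\in F^2$.
The weights of the limit mixed Hodge structure are at most 4, so the image of $N$ lies in
its part of weight 2, which has type $(1,1)$. Therefore the residue vanishes. If we choose
the $A_i$ invariant in $H_3(V_p,\RR)$, the forms $da_i$ are thus holomorphic on $T$.

By the finiteness of the group of components of the N\'eron model, some multiple $m$ of
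the tautological section extends to the semiabelian family over $T$. Its coordinates $z_i$
are holomorphic. Since multiplication by $m$ multiplies $\sigma$ by $m$, the pullback of
$\sigma$ to $T$ is holomorphic. So $\sigma$ has no poles at infinity. The same is then true
for the quotient by $G$.

At a point of $\Delta$, take for $A_1$ the vanishing cycle. By the Morse lemma, $a_1$ is a
local equation of $\Delta$. Let $\tilde V$ be the blowup of the node and $E$ the
exceptional quadric. On $\Delta$, the other $a_i$ are the periods of $\alpha$ along one
half of a symplectic basis of $H_3(\tilde V,\RR)=A_1^\perp/A_1$. If all the $da_i$ vanish
on a vector $v$, then $v$ is tangent to $\Delta$ and $\nabla_v\alpha=0$ in
$H^{2,1}(\tilde V)$. But $\nabla_v\alpha$ is the image of the Kodaira--Spencer class of $v$
under the contraction with $\alpha$,
$$
H^1(\TTT_{\tilde V}(-S))\longrightarrow H^1(\TTT_{\tilde V}(E-S))\simeq
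H^1(\Omega^2_{\tilde V}),
$$
and this map is injective because $H^0(\TTT_{\tilde V}(E)|_E)=0$. The linear system $|S|$
recovers $V_p\subset\PP^4$ from $\tilde V$ up to translations and homotheties, so $v=0$.
Thus the $a_i$ are local coordinates, and $\sigma$ is nondegenerate on $\JJJ$. Lemma
\ref{llx} proves the first assertion.

Suppose now that $B\simeq\PP^{30}/\Gamma$ with $\Gamma\subset PGL_{31}$ finite. Let
$\hat\Gamma\subset GL_{31}$ be the preimage of $\Gamma$, and $W$ the finite normal subgroup
generated by the complex reflections in $\hat\Gamma$. The ring $R$ of $W$-invariants is
polynomial; let $d$ be the greatest common divisor of its degrees. If a scalar $\lambda$
fixes a divisor in $\Spec R$ pointwise, then $\lambda w$ fixes a hyperplane for some
$w\in W$, and so $\lambda\in W$. Hence $R$, with degrees divided by $d$, is the Cox ring
of the weighted projective space $\PP^{30}/W$.

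The map $\PP^{30}/W\to B$ is \'etale in codimension one, so $\PP^{30}/W\simeq\tilde B$ over
$B$. Thus $R\simeq\CC[L]$, and $\hat\Gamma$ acts on it through a surjection onto
$\CC^*\times G$. The space of indecomposable elements of degree $3d$ in $R$ is $L_1^*$. It
has dimension 4, and $G$ acts on it nontrivially.

On the other hand, as $3d>1$, this space is the direct sum of the contributions of the
nontrivial irreducible factors of $W$, and $G$ permutes the summands. By the
Shephard--Todd classification, no degree of an irreducible reflection group occurs more
than twice. So there are at most four nonzero summands, each of dimension $\leq2$. The
group $G$ has no nontrivial action on four points and no nontrivial representation of
dimension $\leq2$. Hence it acts trivially on $L_1^*$, a contradiction.
\end{proof}

\end{document}
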